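# Outlier-robust sparse regression with contaminated design: the rate of efficient estimation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the estimation of a $p$-dimensional $s$-sparse vector in a linear model with Gaussian design, when an adversary replaces a fraction $\varepsilon$ of the $n$ feature-label pairs. The design covariance is unknown and is only required to have a bounded diagonal and a restricted eigenvalue. We prove that a weighted $\ell_1$-penalized Huber's $M$-estimator, computable in polynomial time, has an error of order
$$(s/n)^{1/2}+\varepsilon+(\varepsilon^6s^4/n)^{1/8},$$
up to logarithmic factors. The last term is absent from the minimax rate, and we show that it cannot be avoided in the low-degree polynomial model. Allowing time $p^{O(D)}$ divides this term by $D^{3/8}$, and the lower bound has the same dependence on $D$. As an application, we recover sparse Gaussian graphical models under a fraction of outliers that does not depend on the degree of the graph.

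## 1 Introduction

How accurately can a sparse regression vector be estimated in polynomial time when the outliers affect the features as well as the labels? If only the labels are corrupted, Dalalyan and Thompson (2019) showed that the $\ell_1$-penalized Huber's estimator is minimax-rate-optimal up to logarithms, whatever the covariance of the design. Their argument for contaminated features allows only about $\sqrt n$ outliers, and they left a thorough analysis of this case open.

Later work revealed an obstacle. For unknown covariance and $n\ll p$, the best polynomial-time guarantees we know of are those of Liu and Novikov (2024). They obtain the error $\varepsilon^{1/2}$ from about $s^2$ samples, $\varepsilon^{3/4}$ from about $s^4$ samples, and $\varepsilon^{1-1/(2t)}$ from about $s^{2t}$ samples, for covariances with bounded condition number. They also give evidence that $s^4$ samples are needed to beat $\varepsilon^{1/2}$, and ask for the smallest sample size at which a prescribed error can be reached efficiently.

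In this work we answer that question for Gaussian designs under the restricted eigenvalue condition. The answer holds up to logarithmic factors, and its lower bound is in the low-degree model. The main message is that *after a reweighting that looks only at the features, convex penalized risk minimization attains the best rate available to low-degree methods.*

Let $(X_i^\circ,y_i^\circ)$, $i=1,\dots,n$, be iid pairs with
$$y_i^\circ=(X_i^\circ)^\top\beta^*+\xi_i,\qquad X_i^\circ\sim\mathcal N_p(0,\Sigma),\qquad \|\beta^*\|_0\le s .$$
We write $\|v\|_\Sigma=\|\Sigma^{1/2}v\|_2$ and make two assumptions.

* **Design.** $\Sigma_{jj}\le1$ for all $j$, and $\Sigma$ satisfies $\mathrm{RE}(s,5)$ with a constant $\varkappa\in(0,1]$. That is, $\|v\|_\Sigma\ge\varkappa\|v_J\|_2$ whenever $|J|\le s$ and $\|v_{J^c}\|_1\le5\|v_J\|_1$. The matrix $\Sigma$ may be singular.
* **Noise.** $\xi_i$ is independent of $X_i^\circ$, and $\mathbb P(|\xi_i|\le a)\ge a/(2\sigma)$ for $0\le a\le\sigma$. This covers $\mathcal N(0,\sigma^2)$ and the Cauchy law with scale $\sigma$.

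An adversary inspects the sample and replaces the pairs indexed by a set $O$ with arbitrary ones. We observe the result $(X_i,y_i)$ and know an integer $o\ge1$ with $|O|\le o$. For a tolerance level $\delta\in(0,1)$, put
$$\varepsilon=o/n,\qquad \ell=\log(e/\varepsilon),\qquad L=\log(np/\delta),\qquad \zeta=\sqrt{L/n}.$$
Throughout, $n\ge6$, and $c,C$ denote positive universal constants.

Under Huber's contamination and Gaussian noise, the minimax rate is $\sigma\{(s\log(p/s)/n)^{1/2}+\varepsilon\}$ (Chen et al., 2016; Gao, 2020). The estimators known to attain it are intractable. We study
$$\hat\beta\in\arg\min_{\beta\in\mathbb R^p}\Big\{\frac1n\sum_{i=1}^nw_i\,\Phi_\tau(y_i-X_i^\top\beta)+\lambda\|\beta\|_1\Big\},\tag{1}$$
where $w_i\in[0,1]$ are weights. Here $\Phi_\tau(u)$ equals $u^2/(2\tau)$ for $|u|<\tau$ and $|u|-\tau/2$ otherwise. Any threshold $\tau\in[0,\sigma]$ is allowed, so $\tau=0$ requires no knowledge of $\sigma$. We prove that, with suitable weights, the error is at most $C\sigma r_n$, where
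$$r_n=\Big(\frac{sL}{n\varkappa^2}\Big)^{1/2}+\varepsilon\sqrt{\log(e/\varepsilon)}+\Big(\frac{\varepsilon^6s^4L}{n\varkappa^8}\Big)^{1/8}.\tag{2}$$

Section 2 gives a risk bound for general designs and weights. Section 3 constructs the weights for Gaussian designs, and Section 4 contains the lower bound. Sections 5 and 6 discuss prior work and extensions, and Section 7 concludes. The proofs are in the supplementary material.

## 2 Risk bound for the weighted $\ell_1$-penalized Huber's $M$-estimator

Two properties drive the analysis. They are counterparts of the transfer principle and the incoherence property of Dalalyan and Thompson (2019). The first says that the clean loss is curved. The second says that neither the outliers kept by the weights nor the clean points discarded by them are aligned with a direction of small $\ell_1$ norm. Let $\bar w_i=w_i\mathbf 1(i\notin O)$.

**Definition 1.** (i) The clean sample satisfies $\mathrm{TP}(\mathsf a_1;\mathsf a_2)$ at radius $R$ if, whenever $\|v\|_\Sigma\le\sigma$ and $\|v\|_1\le R$,
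$$\frac1n\sum_{i=1}^n\big\{\Phi_\tau(\xi_i-v^\top X_i^\circ)-\Phi_\tau(\xi_i)\big\}\ge \frac{\mathsf a_1}{\sigma}\|v\|_\Sigma^2-\mathsf a_2R .$$
(ii) The weights satisfy $\mathrm{IP}(\mathsf b_1;\mathsf b_2)$ if, for all $v\in\mathbb R^p$,
$$\frac1n\sum_{i\in O}w_i|v^\top X_i|+\frac1n\sum_{i=1}^n(1-\bar w_i)|v^\top X_i^\circ|\le\mathsf b_1\|v\|_\Sigma+\mathsf b_2\|v\|_1 .$$

**Theorem 1.** *Let $\lambda\ge6(\mathsf a_2+\mathsf b_2)$ be positive and suppose that $r:=\mathsf b_1+2\lambda\sqrt s/\varkappa\le\mathsf a_1/2$. If $\mathrm{IP}(\mathsf b_1;\mathsf b_2)$ holds and $\mathrm{TP}(\mathsf a_1;\mathsf a_2)$ holds at radius $\sigma r^2/(\mathsf a_1\lambda)$, then every solution of (1) satisfies*
$$\|\hat\beta-\beta^*\|_\Sigma\le 2\sigma r/\mathsf a_1 .$$

This statement is deterministic and does not use Gaussianity. The difficulty is to find weights with small $\mathsf b_1$ and $\mathsf b_2$ when $\Sigma$ is unknown and cannot be estimated in operator norm.

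## 3 The case of Gaussian design

For a matrix $M$ write $M[v]=v^\top Mv$, and for a tensor $F$ of order four write $F[v]=\sum F_{jklm}v_jv_kv_lv_m$. The norms $\|\cdot\|_1$ and $\|\cdot\|_\infty$ of matrices and tensors are entrywise. Define
$$\mathcal W=\Big\{w\in[0,1]^n:\sum_i(1-w_i)\le o\Big\},\qquad M(w)=\frac1n\sum_{i=1}^nw_iX_iX_i^\top .$$
The following scheme uses a universal constant $\Lambda$, specified in Section A.2.

* **Initialization.** Let $w^{(0)}$ be zero on the $o$ rows with the largest $\|X_i\|_\infty$ and one elsewhere.
* **Step $t=1,\dots,T=\lceil\log_2n\rceil$.** Let $w^{(t)}$ be any $w\in\mathcal W$ for which there is a tensor $F$ with $\|F\|_\infty\le\Lambda\zeta$ such that
$$3\{1+\Lambda(\varepsilon\ell+\zeta)\}\,M(w^{(t-1)})[v]^2+F[v]-\frac1n\sum_{i=1}^nw_i(v^\top X_i)^4\tag{3}$$
is a sum of squares of polynomials in $v$.
* **Output.** $w=w^{(T)}$.

Each step is a semidefinite feasibility problem of size polynomial in $(n,p)$. As usual, we treat such problems as exactly solvable; a small numerical violation of (3) can be absorbed in $F$.

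**Theorem 2.** *Assume that $n\ge L^3$ and $\varepsilon\ell+\zeta\le c$.*

(i) *For each $R>0$, $\mathrm{TP}(1/256;C\zeta)$ holds at radius $R$ with probability at least $1-e^{-2L}$.*

(ii) *With probability at least $1-\delta/2$, for every contamination, all the steps are feasible and the output satisfies $\mathrm{IP}(\mathsf b_1;\mathsf b_2)$ with*
$$\mathsf b_1=C\varepsilon\sqrt\ell,\qquad \mathsf b_2=C(\zeta+\varepsilon^{3/4}\zeta^{1/4}).$$
*On the same event, for all $v\in\mathbb R^p$,*
$$\big|M(w)[v]-\Sigma[v]\big|\le C\varepsilon\ell\,\Sigma[v]+C(\zeta+\sqrt{\varepsilon\zeta})\|v\|_1^2 .\tag{4}$$

Part (ii) uses no property of $\Sigma$ other than $\Sigma_{jj}\le1$. In particular, the first term in (4) is a relative error, however ill-conditioned $\Sigma$ is.

Let us sketch the proof. Outliers can only inflate a second-moment matrix, so $M(w^{(t-1)})$ is never much smaller than $\Sigma$. This keeps the indicator of the clean points feasible. Conversely, the clean points use up almost all of the Gaussian fourth moment $3\Sigma[v]^2$, so (3) leaves little room for the outliers. Since their total weight is at most $\varepsilon$, the Cauchy–Schwarz inequality shows that each step halves the excess of $M$ over $\Sigma$, down to the level in (4).

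The sketch also explains the exponents. The sampling error is $\zeta$ for fourth moments. One application of Cauchy–Schwarz turns it into $\sqrt{\varepsilon\zeta}$ for second moments, and another into $\varepsilon^{3/4}\zeta^{1/4}$ for first moments.

**Theorem 3.** *There are universal constants $\mathsf d_1,\mathsf d_2,\mathsf d_3>0$ with the following property. If $n\ge L^3$ and $r_n\le\mathsf d_1$, then the estimator (1), with the above weights and $\lambda=\mathsf d_2(\zeta+\varepsilon^{3/4}\zeta^{1/4})$, satisfies with probability at least $1-\delta$*
$$\|\hat\beta-\beta^*\|_\Sigma\le\mathsf d_3\,\sigma r_n .$$

The estimator does not depend on $\Sigma$, $\varkappa$ or $s$, and the bound does not involve $\|\beta^*\|$. If $n\gtrsim s^4L/\varkappa^8$, a universal fraction of outliers is tolerated. If $n\gtrsim s^4L/(\varkappa^8\varepsilon^2)$, the error is $O(\sigma\varepsilon\sqrt{\log(e/\varepsilon)})$, with no dependence on $\varkappa$.

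The last term of (2) decreases when more computation is allowed. It suffices to apply the reweighting to sums of $D$ features.

**Theorem 4.** *Let $1\le D\le s$ be an integer such that $n\ge(2DL)^3$, and suppose that*
$$r_{n,D}:=\Big(\frac{sL}{n\varkappa^2}\Big)^{1/2}+\varepsilon\sqrt\ell+\Big(\frac{\varepsilon^6s^4L}{nD^3\varkappa^8}\Big)^{1/8}\le c .$$
*There are weights computable in time $n^{O(1)}(2p)^{O(D)}$ for which the estimator (1), with $\lambda=C(\zeta+\varepsilon^{3/4}\zeta^{1/4}D^{-3/8})$, satisfies $\|\hat\beta-\beta^*\|_\Sigma\le C\sigma r_{n,D}$ with probability at least $1-\delta$.*

## 4 Optimality of the rate

The first two terms of (2) are minimax-optimal up to logarithms when $\varkappa\asymp1$. For the third we use the low-degree framework (Kunisky et al., 2019), in which polynomials of degree $D$ stand for algorithms running in time $\exp(\tilde O(D))$.

Let $\mathcal G$ be the class of models with $\|\beta^*\|_0\le s$, $\Sigma_{jj}\le1$, $\Sigma\succeq I/2$, and noise $\mathcal N(0,\sigma^2)$ with $\sigma^2\in[1/2,1]$.

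**Theorem 5.** *Let $s\le p$ and $0<\varepsilon<1$, let $D\ge1$ be an integer with $n\varepsilon^2\ge D$, and put*
$$b=\min\Big\{1,\;2^{-8}\Big(\frac{\varepsilon^6s^4}{nD^3}\Big)^{1/8}\Big\}.$$
*There are a matrix $\Sigma_0$ and two distributions $\mathbb Q,\mathbb P$ of the data with the following properties.*

(i) *Under $\mathbb Q$, the data are a clean sample from the model in $\mathcal G$ with $\Sigma=\Sigma_0$, $\beta^*=0$ and $\sigma=1$.*

(ii) *Under $\mathbb P$, they are a contaminated sample from a random model in $\mathcal G$ with $\Sigma\preceq\Sigma_0$ and $\|\beta^*\|_\Sigma=b\sigma$. Only features are altered, and $|O|\le o$ with probability at least $1-e^{-o/6}$.*

(iii) *If $f\in L^2(\mathbb Q)$ is a polynomial of degree at most $D$ in the features, with coefficients that are arbitrary functions of the labels, then*
$$(\mathbb E_{\mathbb P}f-\mathbb E_{\mathbb Q}f)^2\le(e^{15s^2/p}-1)\,\mathrm{Var}_{\mathbb Q}f .$$

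Suppose that an estimator has error at most $b\sigma/4$ with high probability over $\mathcal G$. Then $\|\hat\beta\|_{\Sigma_0}\le b/4$ under $\mathbb Q$ and $\|\hat\beta\|_{\Sigma_0}>b/2$ under $\mathbb P$, so it distinguishes the two distributions. By (iii), no polynomial of degree $D$ separates them, even weakly, when $s^2/p\to0$.

The condition $n\varepsilon^2\ge D$ is harmless: if it fails, the third term of $r_{n,D}$ is at most $(sL/n\varkappa^2)^{1/2}$. Hence, for $\varkappa\asymp1$ and $s^2\ll p$, Theorems 3 and 4 are matched up to logarithmic factors throughout their range. Ignoring these factors, the sample size needed for an error $\sigma r$ in polynomial time, with $\varepsilon\lesssim r\lesssim1$, is
$$n\asymp \frac{s}{r^2}+\frac{\varepsilon^6s^4}{r^8}.$$

Theorem 5 is unconditional, but it concerns a restricted class of tests. For general algorithms it is evidence and not a proof, and low-degree predictions can fail (Jia and Vijayaraghavan, 2026).

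## 5 Prior work

For label contamination, see Dalalyan and Thompson (2019), Thompson (2020) and, for a related model with clean features, Diakonikolas et al. (2026). For contaminated features with *known* covariance, nearly optimal errors are attainable from about $s^2$ samples (Balakrishnan et al., 2017; Liu et al., 2020; Sasai and Fujisawa, 2022). Brennan and Bresler (2020) derived an $s^2$ barrier from a variant of the planted clique conjecture.

Filtering the features before minimizing Huber's loss is an idea of Pensia et al. (2020). It was carried over to sparse regression by Sasai and Fujisawa (2022) and by Liu and Novikov (2024), whose work is the closest to ours. The latter use sum-of-squares bounds on higher moments and cover heavy-tailed designs, which we do not. For Gaussian designs, Theorem 3 reaches $\varepsilon\sqrt{\log(e/\varepsilon)}$ with fourth moments alone and needs no bound on the condition number. When the condition number is bounded and $s^2/\varepsilon\ll n\ll\varepsilon^2s^4$, their $\sqrt\varepsilon$ bound is smaller than (2). Theorem 5 indicates that this advantage cannot extend to the restricted eigenvalue class.

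Our reweighting borrows from robust Gaussian estimation. Iterative refinement of a covariance estimate goes back to Diakonikolas et al. (2016). The comparison of fourth moments with three times the squared second moments is used by Kothari et al. (2022). Diakonikolas et al. (2022) combined it with entrywise concentration to estimate a sparse mean to error $\tilde O(\varepsilon)\|\Sigma\|_{\mathrm{op}}^{1/2}$ from $\tilde O(s^4/\varepsilon^2)$ samples. What we add is a contraction that separates a relative error from an $\ell_1$ remainder, and gives the sharp size of that remainder at every sample size.

Our hard instance matches three moments conditionally on the label, following Diakonikolas, Kane and Stewart (2017) and Diakonikolas, Kong and Stewart (2019). The lower bound of Liu and Novikov (2024) concerns the error level $\sqrt\varepsilon$ with $\varepsilon\gtrsim1/\log p$, whereas Theorem 5 gives the whole curve. Adil et al. (2026) study the role of the condition number in dense regression. Trade-offs between time and sample size similar to Theorem 4 are known for sparse matrix and tensor PCA (Ding et al., 2024; Choo and d'Orsi, 2021).

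## 6 Extensions

**Gaussian graphical models.** Suppose that only the $X_i$ are observed. Assume that $\Sigma_{jj}\le1$, that $\Sigma\succeq\varkappa^2I$, and that $\Omega=\Sigma^{-1}$ has at most $s$ nonzero off-diagonal entries per row. Let $\rho_{jk}=-\Omega_{jk}/\sqrt{\Omega_{jj}\Omega_{kk}}$ be the partial correlations.

Compute the weights once. Then, following Meinshausen and Bühlmann (2006), regress each coordinate $j$ on the others, using (1) with $\tau=0$ and $\lambda$ as in Theorem 3. Call the result $\hat\beta^{(j)}$ and set $\hat\rho_{jk}=|\hat\beta^{(j)}_k\hat\beta^{(k)}_j|^{1/2}$.

**Corollary 1.** *If $n\ge L^3$ and $r_n\le\mathsf d_1$, then with probability at least $1-\delta$,*
$$\max_{j\ne k}\big|\hat\rho_{jk}-|\rho_{jk}|\big|\le\mathsf d_3r_n .$$

Thresholding thus recovers the graph whenever all nonzero $|\rho_{jk}|$ exceed $2\mathsf d_3r_n$. With a sample size polynomial in $s$ and logarithmic in $p$, this only requires $\varepsilon\sqrt{\log(e/\varepsilon)}\lesssim\rho_{\min}$, the smallest nonzero $|\rho_{jk}|$. By comparison, the trimming method of Liu et al. (2019) requires $\varepsilon\lesssim s^{-1/2}$.

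**Other designs.** Theorem 1 applies to any design, but (3) relies on the exact Gaussian kurtosis. We have not determined the analogue of (2) for sub-Gaussian or heavy-tailed features.

## 7 Conclusion

We have shown that a weighted $\ell_1$-penalized Huber's $M$-estimator attains the rate (2) under adversarial contamination of both features and labels, with unknown covariance. Up to logarithms, this rate and its improvement with running time are optimal in the low-degree model.

Several questions remain. Our lower bound requires $s^2\ll p$ and does not address the dependence on $\varkappa$. The logarithmic factors are not matched. It would also be valuable to derive the third term of (2) by reduction from a standard average-case assumption.

# Supplementary material

Section A is deterministic. It proves Theorem 1 and analyzes the reweighting under three conditions on the clean design. Section B verifies these conditions and the transfer principle for Gaussian samples. Section C proves Theorem 5, and Section D deduces the remaining results. We write $\langle A,B\rangle=\mathrm{tr}(AB)$ for symmetric matrices, and $X^\circ$ for a generic $\mathcal N_p(0,\Sigma)$ vector.

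## A Main technical results for general design matrices

### A.1 Transfer principle and incoherence imply the risk bound

*Proof of Theorem 1.* Let $G(v)$ be the objective of (1) at $\beta^*+v$ minus its value at $\beta^*$. Then $G$ is convex and $G(0)=0$. Put
$$t_0=2\sigma r/\mathsf a_1\le\sigma,\qquad R=\sigma r^2/(\mathsf a_1\lambda).$$
Fix $v$ with $t:=\|v\|_\Sigma\le t_0$ and $\|v\|_1\le R$.

Since $\Phi_\tau$ is 1-Lipschitz, the increment of the weighted loss is at least the left-hand side of TP minus the left-hand side of IP. It is therefore at least $\mathsf a_1t^2/\sigma-\mathsf b_1t-\lambda R/6$.

Let $S$ be the support of $\beta^*$. If $\|v_{S^c}\|_1>5\|v_S\|_1$, then $\|v_S\|_1\le\|v\|_1/6$. Otherwise $\|v_S\|_1\le\sqrt s\,t/\varkappa$ by the RE condition. In both cases
$$\|\beta^*+v\|_1-\|\beta^*\|_1\ge\|v\|_1-2\|v_S\|_1\ge\tfrac23\|v\|_1-2\sqrt s\,t/\varkappa .$$
Hence
$$G(v)\ge\mathsf a_1t^2/\sigma-rt+\tfrac23\lambda\|v\|_1-\tfrac16\lambda R .$$

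The quantity $\mathsf a_1t^2/\sigma-rt$ equals $2\lambda R$ at $t=t_0$ and is never below $-\lambda R/4$. Thus $G(v)>0$ if $t=t_0$ or $\|v\|_1=R$. By convexity, every minimizer of $G$ satisfies $\|v\|_\Sigma<t_0$. ∎

### A.2 Regularity of the clean design implies incoherence

We call the clean design *regular* with constant $C_0\ge3$ if the following hold.

* **(R1)** $\max_i\|X_i^\circ\|_\infty^2\le6L$.
* **(R2)** For $k=2,4$, $\big\|\frac1n\sum_i(X_i^\circ)^{\otimes k}-\mathbb E(X^\circ)^{\otimes k}\big\|_\infty\le C_0\zeta$.
* **(R3)** For $k=1,2$, every $A\succeq0$ and every $u\in[0,1]^n$ with $\sum_i(1-u_i)\le2o$,
$$\frac1n\sum_{i=1}^nu_iA[X_i^\circ]^k\ge\mathbb E\,A[X^\circ]^k-C_0\varepsilon\ell^k\langle\Sigma,A\rangle^k-C_0\zeta\|A\|_1^k .$$

Note that (R3) applies to $u=\bar w$ for every $w\in\mathcal W$. In this section the design is regular, $\Lambda=25C_0$, and $C_1$ is a constant such that
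$$C_0+48\Lambda+48^2+48C_1\le C_1^2 .$$
We set $\gamma=C_1\varepsilon\ell$. We take $\varepsilon\ell+\zeta$ small enough that $\gamma$, $48\varepsilon$ and $\Lambda(\varepsilon\ell+\zeta)$ are at most one.

**Lemma 1.** *If $N$ is symmetric and $\langle N,A\rangle\le r\|A\|_1$ for all $A\succeq0$, then $N\preceq E$ for a symmetric $E$ with $\|E\|_\infty\le r$.*

*Proof.* The assumption says that $\max_A\min_E\langle N-E,A\rangle\le0$, where $A\succeq0$ has unit trace and $E$ is symmetric with $\|E\|_\infty\le r$. Both sets are convex and compact, so the minimax theorem gives the claim. ∎

**Proposition 1 (feasibility).** *Whatever $w^{(t-1)}\in\mathcal W$ is, the indicator $w^\circ$ of $O^c$ is feasible at step $t$.*

*Proof.* Let $M=M(w^{(t-1)})$ and $a=C_0(\varepsilon\ell+\zeta)\le1/2$. The outliers contribute a positive semidefinite matrix to $M$. So (R3) with $k=1$ and Lemma 1 give
$$(1-a)\Sigma\preceq M+E,\qquad\|E\|_\infty\le C_0\zeta .$$

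Write $f\preccurlyeq g$ if $g-f$ is a sum of squares. If $0\preceq B\preceq B'$, then $B[v]^2\preccurlyeq B'[v]^2$, because the difference $(B'-B)[v]\,(B'+B)[v]$ is a product of sums of squares. Therefore
$$(1-a)^2\Sigma[v]^2\preccurlyeq(M[v]+E[v])^2\preccurlyeq(1+a)M[v]^2+(2/a)E[v]^2 .$$
We have $(1-a)^{-2}\le1+6a\le4$ and $(1+6a)(1+a)\le1+10a$. Moreover, $(2/a)\|E\otimes E\|_\infty\le2C_0\zeta$. Hence
$$3\Sigma[v]^2\preccurlyeq3(1+10a)M[v]^2+F_1[v],\qquad\|F_1\|_\infty\le24C_0\zeta .$$

Finally, (R2) yields a tensor $F_2$ with $\|F_2\|_\infty\le C_0\zeta$ such that
$$\frac1n\sum_iw_i^\circ(v^\top X_i)^4\preccurlyeq\frac1n\sum_i(v^\top X_i^\circ)^4=3\Sigma[v]^2+F_2[v].$$
The tensor $F=F_1+F_2$ has the required properties. ∎

**Proposition 2 (contraction).** *Suppose that $M=M(w^{(t-1)})$ satisfies*
$$\langle M,A\rangle\le(1+\gamma)\langle\Sigma,A\rangle+r\|A\|_1\quad\text{for all }A\succeq0 .\tag{5}$$
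*Then every $w$ feasible at step $t$ satisfies, for all $A\succeq0$,*
$$\frac1n\sum_{i\in O}w_iA[X_i]\le\gamma\langle\Sigma,A\rangle+\Big(\frac r2+C\sqrt{\varepsilon\zeta}\Big)\|A\|_1 .\tag{6}$$

*Proof.* Normalize $\|A\|_1=1$ and set $m=\langle\Sigma,A\rangle\le1$. We average (3) over $v\sim\mathcal N(0,A)$. Isserlis' formula gives $\mathbb E(v^\top x)^4=3A[x]^2$ and $|\mathbb EF[v]|\le3\|F\|_\infty$. It also gives
$$m_2:=\mathbb E\,\Sigma[v]^2=m^2+2\,\mathrm{tr}(\Sigma A\Sigma A)=\mathbb E\,A[X^\circ]^2\le3m^2 .$$
With $a=\Lambda(\varepsilon\ell+\zeta)$, the nonnegativity of (3) implies
$$\frac1n\sum_{i=1}^nw_iA[X_i]^2\le(1+a)\,\mathbb EM[v]^2+\Lambda\zeta .$$

By (5) and Lemma 1, $0\le M[v]\le(1+\gamma)\Sigma[v]+E[v]$ with $\|E\|_\infty\le r$. For $b=48\varepsilon$ we get
$$\mathbb EM[v]^2\le(1+b)(1+\gamma)^2m_2+(2/b)\cdot3r^2 .$$
As $a,b,\gamma\le1$, we have $(1+a)(1+b)(1+\gamma)^2\le1+16(a+b+\gamma)$. Thus
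$$\frac1n\sum_{i=1}^nw_iA[X_i]^2\le m_2+48(a+b+\gamma)m^2+\frac{r^2}{4\varepsilon}+\Lambda\zeta .$$

Now subtract the contribution of the clean points, bounded below by (R3) with $k=2$. The term $m_2$ cancels. Using $\ell\ge1$, $m\le1$ and the choice of $C_1$, we obtain
$$\frac1n\sum_{i\in O}w_iA[X_i]^2\le C_1^2\varepsilon\ell^2m^2+\frac{r^2}{4\varepsilon}+(49\Lambda+C_0)\zeta .$$
Since $\frac1n\sum_{i\in O}w_i\le\varepsilon$, the Cauchy–Schwarz inequality gives (6). ∎

**Proposition 3.** *The output of the reweighting satisfies the conclusions of Theorem 2(ii).*

*Proof.* By (R1), at most $o$ observed rows have $\|X_i\|_\infty^2>6L$, and $w^{(0)}$ removes them. So $M(w^{(0)})$ satisfies (5) with $r_0=6L$.

By (R2), the clean points contribute at most $\langle\Sigma,A\rangle+C_0\zeta\|A\|_1$ to $\langle M(w),A\rangle$. Put $\eta=\zeta+\sqrt{\varepsilon\zeta}$. Propositions 1 and 2 show by induction that $M(w^{(t)})$ satisfies (5) with $r_t=r_{t-1}/2+C\eta$. In particular, $r_{T-1}\le12\zeta^2+2C\eta$.

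Take $A=vv^\top$. Apply (6) at the last step for the outliers, and combine (R2) with (R3) for the discarded clean points. This gives
$$\frac1n\sum_{i\in O}w_i(v^\top X_i)^2+\frac1n\sum_{i=1}^n(1-\bar w_i)(v^\top X_i^\circ)^2\le C\big(\varepsilon\ell\,\Sigma[v]+\eta\|v\|_1^2\big).\tag{7}$$

Together with (R2), this proves (4). The coefficients on the left of (7) sum to at most $3\varepsilon$, so Cauchy–Schwarz yields $\mathrm{IP}(C\varepsilon\sqrt\ell;C\sqrt{\varepsilon\eta})$. It remains to note that $\sqrt{\varepsilon\eta}\le\zeta+2\varepsilon^{3/4}\zeta^{1/4}$. ∎

## B Properties of Gaussian matrices

In this section $L$ may be any number such that $L\ge\log(np/\delta)$ and $n\ge L^3$, and $\zeta=\sqrt{L/n}$.

**Lemma 2.** *Let $k\in\{1,2,4\}$ and $Z_i=(X_i^\circ)^{\otimes k}$. Let $\varphi(\xi,\cdot)$ be 1-Lipschitz with $\varphi(\xi,0)=0$. With probability at least $1-e^{-2L}$,*
$$\sup_{\|a\|_1\le1}\Big|\frac1n\sum_{i=1}^n\varphi(\xi_i,\langle a,Z_i\rangle)-\mathbb E\varphi(\xi_1,\langle a,Z_1\rangle)\Big|\le C\zeta .$$

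*Proof.* Let $q=2L$ and let $\epsilon_i$ be Rademacher variables. By symmetrization and the contraction principle (Ledoux and Talagrand, 1991, Theorem 4.12), the $L^q$ norm of the supremum is at most
$$4\Big\|\max_j\Big|\frac1n\sum_i\epsilon_iZ_{ij}\Big|\Big\|_{L^q}\le 4p^{4/q}\max_j\Big\|\frac1n\sum_i\epsilon_iZ_{ij}\Big\|_{L^q}.$$
Here $p^{4/q}\le e^2$. For iid symmetric variables $Y_i$ and $2\le q\le 2n$, Latała (1997, Corollary 2) proved that
$$\Big\|\sum_{i=1}^nY_i\Big\|_{L^q}\le C\sup_{2\le t\le q}\frac qt\Big(\frac nq\Big)^{1/t}\|Y_1\|_{L^t}.$$

Hölder's inequality gives $\|Z_{ij}\|_{L^t}\le Ct^2$. The function $t\mapsto t(n/q)^{1/t}$ attains its maximum over $[2,q]$ at an endpoint. The last display is therefore at most $C(\sqrt{nq}+q^2)$, which is at most $Cn\zeta$ because $n\ge L^3$. Markov's inequality completes the proof. ∎

**Proposition 4.** *With probability at least $1-\delta/2$, the clean design is regular with a universal constant $C_0$. On the same event, $(GX_i^\circ)_i$ is regular with respect to $G\Sigma G$, for every diagonal $G$ with entries in $[0,1]$.*

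*Proof.* Condition (R1) fails with probability at most $2npe^{-3L}\le2e^{-2L}$. Condition (R2) is Lemma 2 with $\varphi(\xi,z)=z$.

For (R3), apply Lemma 2 to tensors of order $2k$ and $\varphi(\xi,z)=\min(z,H^k)$. We do this for $k=1,2$ and for every $H$ in the grid $\{4\ell\,2^{-j}:0\le j\le\log_2n\}$. The total failure probability is at most $(2\log_2n+6)e^{-2L}\le\delta/2$.

Let $A\succeq0$ with $\|A\|_1=1$, and put $m=\langle\Sigma,A\rangle\le1$ and $Q=A[X^\circ]$. If $m\le1/n$, the right-hand side of (R3) is nonpositive, since $\mathbb EQ^k\le3m^k$. Otherwise, choose $H$ in the grid with $4\ell m\le H\le8\ell m$.

The variable $Q/m$ is a convex combination of $\chi^2_1$ variables, so Jensen's inequality gives $\mathbb Ee^{Q/(4m)}\le\sqrt2$. Integrating the resulting tail bound gives $\mathbb E(Q^k-H^k)_+\le C\varepsilon\ell^km^k$. Consequently,
$$\frac1n\sum_iu_iA[X_i^\circ]^k\ge\frac1n\sum_i\min(A[X_i^\circ]^k,H^k)-2\varepsilon H^k\ge\mathbb EQ^k-C\varepsilon\ell^km^k-C\zeta ,$$
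where we used Lemma 2 with $a=A^{\otimes k}$. This is (R3).

For the last claim, multiplication by $G$ does not increase the entrywise norms in (R1) and (R2). Also $A[Gx]=(GAG)[x]$ and $\|GAG\|_1\le\|A\|_1$, which gives (R3). ∎

**Proposition 5.** *For each $R>0$, $\mathrm{TP}(1/256;C\zeta)$ holds at radius $R$ with probability at least $1-e^{-2L}$.*

*Proof.* Apply Lemma 2 with $k=1$ and $\varphi(\xi,z)=\{\Phi_\tau(\xi-Rz)-\Phi_\tau(\xi)\}/R$. It remains to bound the expected increment from below when $t=\|v\|_\Sigma\le\sigma$.

Let $V$ be uniform on $[-\tau,\tau]$ and $U\sim\mathcal N(0,1)$, independent of each other and of $\xi$. We have $\Phi_\tau(u)=\mathbb E|u+V|-\tau/2$. Put $\xi'=\xi+V$. By the symmetry of $U$,
$$\mathbb E\{\Phi_\tau(\xi-tU)-\Phi_\tau(\xi)\}=\mathbb E(t|U|-|\xi'|)_+\ge\frac t2\,\mathbb P(|U|\ge1)\,\mathbb P(|\xi'|\le t/2).$$

We claim that $\mathbb P(|\xi'|\le a)\ge a/(16\sigma)$ for $0<a\le\sigma$. If $\tau\le a/2$, this probability is at least $\mathbb P(|\xi|\le a/2)\ge a/(4\sigma)$. If $\tau>a/2$, the event $|\xi|\le\tau/2$ has probability at least $\tau/(4\sigma)$. Conditionally on it, $|\xi'|\le a/4$ has probability $a/(4\tau)$, which proves the claim.

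Since $\mathbb P(|U|\ge1)>1/4$, the expected increment is at least $t^2/(256\sigma)$. ∎

## C Proof of the lower bound

### C.1 Matching three moments

**Lemma 3.** *Let $h\in(0,1]$ and $0\le m\le\sqrt{h\varepsilon}/16$. There is a pair of random variables $(y,t)$ such that $y\sim\mathcal N(0,1)$, $\mathbb P(t\ne my)\le\varepsilon/2$, $t^2\le16h/\varepsilon$, and*
$$\mathbb E[t\mid y]=0,\qquad\mathbb E[t^2\mid y]=h,\qquad\mathbb E[t^3\mid y]=0 .$$

*Proof.* Given $y$, let $\mu=my$ and $q=\min\{1,\varepsilon(1+y^2)/4\}$. If $q<1$, then $|\mu|\le\sqrt{hq}/8$. Define
$$\rho_1=-\frac{(1-q)\mu}{\sqrt{hq}},\qquad\rho_2=1-\frac{(1-q)\mu^2}{h},\qquad\rho_3=-\frac{(1-q)\mu^3\sqrt q}{h^{3/2}} .$$
Each of $|\rho_1|$, $|\rho_2-1|$, $|\rho_3|$ is at most $1/8$. Hence the numbers
$$\pi_{\pm2}=\frac1{16}\pm\frac{\rho_3-\rho_1}{12},\qquad\pi_{\pm1}=\frac{2\rho_2-1}4\pm\frac{4\rho_1-\rho_3}6,\qquad\pi_0=\frac{11}8-\rho_2$$
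are nonnegative. They form the law of a variable $W\in\{0,\pm1,\pm2\}$ whose first three moments are $\rho_1,\rho_2,\rho_3$.

Let $t=\mu$ with probability $1-q$, and $t=\sqrt{h/q}\,W$ otherwise. The moment identities follow by substitution. The other two claims follow from $\mathbb Eq\le\varepsilon/2$ and $q\ge\varepsilon/4$. ∎

### C.2 The two distributions

Put $\omega=\frac1{64}\{\varepsilon^2/(nD^3)\}^{1/4}$. Since $n\varepsilon^2\ge D$, we have $\omega\le\varepsilon/(64D)$. Choose a latent sparsity $s_0$, a number of copies $k$ and a variance $h$ by
$$(s_0,k,h)=\begin{cases}(s,\;1,\;s\omega)&\text{if }s\omega\le1,\\ \big(\lceil1/\omega\rceil,\;\lfloor s/\lceil1/\omega\rceil\rfloor,\;1\big)&\text{otherwise.}\end{cases}$$
In both cases,
$$ks_0\le s,\qquad h/s_0\le\omega,\qquad \frac{kh}{1+k(1-h)}\ge \frac{s\omega}4 .$$
Since $b^2\le\varepsilon s\omega/1024$, we can choose $m\le\sqrt{h\varepsilon}/16$ such that $km^2/\{1+k(1-h)\}=b^2$.

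Let $p_0=\lfloor p/k\rfloor$, so that $s_0^2/p_0\le2s^2/p$. Let $\Gamma\in\{0,1\}^{p\times p_0}$ be the matrix that copies each of $p_0$ coordinates $k$ times and pads with zeros. Thus $\Gamma^\top\Gamma=kI$. Under both distributions, the features are generated from latent vectors $z_i\in\mathbb R^{p_0}$ by
$$X_i=(\Gamma z_i+g_i')/\sqrt2,\qquad g_i'\sim\mathcal N_p(0,I)\text{ independent}.$$

Under $\mathbb Q$, all the $z_i$ and $y_i$ are independent standard Gaussians. This gives (i), with $\Sigma_0=(I+\Gamma\Gamma^\top)/2$.

Under $\mathbb P$, draw a uniform subset $S$ of $\{1,\dots,p_0\}$ of size $s_0$, and let $v=\mathbf 1_S/\sqrt{s_0}$. Draw iid pairs $(y_i,t_i)$ from Lemma 3 and set
$$z_i=u_iv+(I-vv^\top)g_i,\qquad u_i=t_i+\sqrt{1-h}\,U_i,$$
where $g_i$ and $U_i$ are independent standard Gaussians. Define the clean features $X_i^\circ$ by the same formulas with $my_i$ in place of $t_i$. Each row is altered independently with probability at most $\varepsilon/2$, so Chernoff's bound gives $\mathbb P(|O|>o)\le e^{-o/6}$.

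Given $v$, the pair $(X_i^\circ,y_i)$ is Gaussian, with
$$\Sigma=\tfrac12\big\{I+\Gamma\big(I-(h-m^2)vv^\top\big)\Gamma^\top\big\},\qquad\mathbb E[y_iX_i^\circ]=m\Gamma v/\sqrt2 .$$
Clearly $I/2\preceq\Sigma\preceq\Sigma_0$ and $\Sigma_{jj}\le1$. The vector $\Gamma v$ is an eigenvector of $\Sigma$ with eigenvalue $\{1+k(1-h+m^2)\}/2$. So $\beta^*$ is proportional to $\Gamma v$ and has at most $ks_0\le s$ nonzero entries. Moreover,
$$\|\beta^*\|_\Sigma^2=\frac{km^2}{1+k(1-h+m^2)}=\frac{b^2}{1+b^2},\qquad\sigma^2=1-\|\beta^*\|_\Sigma^2=\frac1{1+b^2}.$$
This proves (ii).

### C.3 The low-degree bound

Averaging $f$ over the $g_i'$ preserves both expectations and does not increase the degree or the variance. We may therefore assume that $f$ is a function of $(z,y)$.

Let $H_j$ be the orthonormal Hermite polynomials. Put $\psi_j(y)=\mathbb E[H_j(u)\mid y]$ and $a_j=\mathbb E\psi_j(y)^2$. Given $y$, the variable $u$ has the first three moments of $\mathcal N(0,1)$. Hence $a_0=1$ and $a_1=a_2=a_3=0$.

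To bound the other coefficients, we use the identity $\sqrt{j!}\,\psi_j(y)=\mathbb E[(t+\mathrm i\sqrt h\,U)^j\mid y]$. For $j\ge4$, Lemma 3 gives $\mathbb E[|t|^j\mid y]\le h(16h/\varepsilon)^{j/2-1}$, and $\mathbb E|U|^j\le\sqrt{j!}$. It follows that $|\psi_j|\le2^{j/2}h(16h/\varepsilon)^{j/2-1}$, so
$$a_j\le\frac{\varepsilon^2}{256}B^j,\qquad B=\frac{32h}\varepsilon .\tag{8}$$

Expand $f=\sum_{|\alpha|\le D}f_\alpha(y)H_\alpha(z)$ in the product Hermite basis. The labels have the same law under $\mathbb P$ and $\mathbb Q$, so Cauchy–Schwarz gives
$$(\mathbb E_{\mathbb P}f-\mathbb E_{\mathbb Q}f)^2\le\mathrm{Var}_{\mathbb Q}f\sum_{0<|\alpha|\le D}\mathbb E\big(\mathbb E_{\mathbb P}[H_\alpha(z)\mid y]\big)^2 .$$
For a single row,
$$\mathbb E[H_\alpha(z_i)\mid y_i,v]=(|\alpha|!/\alpha!)^{1/2}\,v^\alpha\,\psi_{|\alpha|}(y_i).$$
By the multinomial theorem, the sum above equals $\mathbb E\Psi(v^\top v')-1$. Here $v'$ is an independent copy of $v$, and $\Psi(x)$ is the truncation at degree $D$ of the power series $(\sum_ja_jx^j)^n$.

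Write $v^\top v'=J/s_0$, where $J=|S\cap S'|$. If $J=0$, then $\Psi=1$. If $J\ge1$, let $x_0=\min(J,D)/s_0$. Then $Bx_0\le32D\omega/\varepsilon\le1/2$, and (8) yields
$$n\sum_{j\ge4}a_jx_0^j\le\frac{n\varepsilon^2}{128}B^4x_0^4\le\frac{8192\,n\,\omega^4D^3}{\varepsilon^2}\,J\le J .$$
The coefficients of $\Psi$ are nonnegative and its degree is at most $D$. Therefore
$$\Psi(J/s_0)\le\max(1,J/D)^D\,\Psi(x_0)\le e^{2J}.$$
Finally, $\mathbb P(J=j)\le(s_0^2/p_0)^j/j!$, so $\mathbb E\Psi\le\exp(e^2s_0^2/p_0)\le e^{15s^2/p}$. This proves (iii) and Theorem 5. ∎

## D Propositions imply theorems

**Proof of Theorem 2.** Part (i) is Proposition 5. Part (ii) follows from Propositions 1, 3 and 4. ∎

**Proof of Theorem 3.** Since $\varkappa\le1\le s$, the condition $r_n\le\mathsf d_1$ makes $\varepsilon\ell+\zeta$ small, so Theorem 2 applies. For $\mathsf d_2$ large enough, $\lambda\ge6(\mathsf a_2+\mathsf b_2)$. The quantity $r$ of Theorem 1 is deterministic and at most $Cr_n$, hence at most $\mathsf a_1/2$ for $\mathsf d_1$ small enough. Theorem 1 gives the claim, with failure probability at most $\delta/2+e^{-2L}\le\delta$. ∎

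**Proof of Theorem 4.** Let $\mathcal A$ be the set of sums of $D$ signed canonical basis vectors, with repetitions allowed. Then $|\mathcal A|\le(2p)^D$. Put $L'=2DL\ge\log(n|\mathcal A|/\delta)$ and $\zeta'=\sqrt{L'/n}$, and note that $\zeta'\le\sqrt2\,r_{n,D}$ is small. For $a\in\mathcal A$ define
$$\nu_a=4\,\mathrm{median}_i|a^\top X_i|+\sqrt D .$$

By Hoeffding's inequality and a union bound, the following holds for all $a$ with probability at least $1-\delta/4$. Each of the events $|a^\top X_i^\circ|<\|a\|_\Sigma/4$ and $|a^\top X_i^\circ|>2\|a\|_\Sigma$ occurs for at most $0.3n$ indices. Since $\varepsilon\le0.1$, this implies
$$\|a\|_\Sigma\le\nu_a\le8\|a\|_\Sigma+\sqrt D .$$

Run the reweighting on the lifted features $\tilde X_i=(a^\top X_i/\nu_a)_{a\in\mathcal A}$, with $L'$ in place of $L$. The clean lifted features are obtained from the Gaussian vectors $(a^\top X_i^\circ/\|a\|_\Sigma)_a$, with the convention $0/0=0$, by a diagonal matrix with entries in $[0,1]$. By Propositions 3 and 4, with probability at least $1-\delta/2$ the weights satisfy $\mathrm{IP}(C\varepsilon\sqrt\ell;\mathsf b')$ for the lifted design, where
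$$\mathsf b'=C\big(\zeta'+\varepsilon^{3/4}(\zeta')^{1/4}\big).$$

We return to the original design by Maurey's sampling argument. Given $v\ne0$, let $a$ be the sum of $D$ independent vectors, each equal to $\mathrm{sign}(v_j)e_j$ with probability $|v_j|/\|v\|_1$. Then
$$\mathbb Ea=\frac{Dv}{\|v\|_1},\qquad\mathbb E\|a\|_\Sigma^2\le\frac{D^2\|v\|_\Sigma^2}{\|v\|_1^2}+D .$$
Let $\pi$ be the law of $a$, and define $\tilde v_a=\pi(a)\nu_a\|v\|_1/D$. Then $\tilde v^\top\tilde X_i=v^\top X_i$ for both the observed and the clean rows. The lifted covariance norm of $\tilde v$ is $\|v\|_\Sigma$, and
$$\|\tilde v\|_1\le8\|v\|_\Sigma+9\|v\|_1/\sqrt D .$$

The original design therefore satisfies $\mathrm{IP}(C\varepsilon\sqrt\ell+8\mathsf b';\,9\mathsf b'/\sqrt D)$. We have $\mathsf b'/\sqrt D\le C(\zeta+\varepsilon^{3/4}\zeta^{1/4}D^{-3/8})$. Since $D\le s$, we also have $\mathsf b'\le Cr_{n,D}$. Theorem 1 and Proposition 5 complete the proof. ∎

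**Proof of Corollary 1.** The regression of coordinate $j$ on the others has the $s$-sparse coefficient vector $\beta^{(j)}_k=-\Omega_{jk}/\Omega_{jj}$ and Gaussian noise of variance $\sigma_j^2=1/\Omega_{jj}$. Restricting IP to vectors with $v_j=0$ gives IP for this regression. A union bound over the $p$ transfer principles shows that, with probability at least $1-\delta$, all the errors $\Delta^{(j)}=\hat\beta^{(j)}-\beta^{(j)}$ satisfy $\|\Delta^{(j)}\|_\Sigma\le\mathsf d_3\sigma_jr_n$. Here $\Delta^{(j)}$ is padded with a zero in position $j$.

By Cauchy–Schwarz, $|\Delta_k^{(j)}|\le\sqrt{\Omega_{kk}}\,\|\Delta^{(j)}\|_\Sigma$. Hence both $\sqrt{\Omega_{jj}/\Omega_{kk}}\,\hat\beta_k^{(j)}$ and $\sqrt{\Omega_{kk}/\Omega_{jj}}\,\hat\beta_j^{(k)}$ are within $\mathsf d_3r_n$ of $\rho_{jk}$. The estimator $\hat\rho_{jk}$ is the geometric mean of their absolute values, so it is within $\mathsf d_3r_n$ of $|\rho_{jk}|$. ∎
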